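\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\uu}{\mathfrak{u}}\newcommand{\pp}{\mathfrak{p}}
\newcommand{\bA}{\mathbf{A}}\newcommand{\bG}{\mathbf{G}}\newcommand{\bH}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\tN}{\widetilde{N}}\newcommand{\tM}{\widetilde{\mathcal{M}}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Isom}{Isom}
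\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Et}{Et}

\title{On the Cobordism Classes of Dual Locally Symmetric Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hirzebruch's proportionality principle compares the Pontryagin numbers of dual locally symmetric manifolds, but says nothing about their Stiefel--Whitney numbers. We show that every closed locally symmetric manifold of compact type receives a tangential map of odd degree from a closed arithmetic manifold of the dual noncompact type. The two manifolds are then cobordant, and the mod $2$ cohomology of the first injects into that of the second. There is no restriction on the rank or the type. We deduce that Hirzebruch's proportionality factor can be odd for every symmetric space of equal rank, and that aspherical manifolds of equal dimension with profinitely isomorphic fundamental groups need not be cobordant.
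\end{abstract}

\maketitle

\section{Introduction}

A symmetric space $S$ of noncompact type has a simply connected \emph{compact dual} $\tN$. For example, the dual of complex hyperbolic space is complex projective space, and that of $\mathrm{SL}_3(\R)/\mathrm{SO}(3)$ is $\mathrm{SU}(3)/\mathrm{SO}(3)$. We call two closed manifolds $M$ and $N$ \emph{dual} if their Riemannian universal covers are $S$ and $\tN$. Their tangent bundles have the same structure group, and a map $M\to N$ that pulls back one structure to the other is called \emph{tangential}. Such a map multiplies all characteristic numbers by its degree. Throughout, cobordism means unoriented cobordism.

Hirzebruch \cite{Hi} discovered that the rational characteristic numbers of dual manifolds are proportional. Borel \cite{Bo} showed that every $S$ has a closed quotient $M$. Using a theorem of Deligne--Sullivan \cite{DS}, Okun \cite{Ok} constructed a tangential map to $\tN$ from a finite cover of any such $M$, and showed that its degree can be taken to be nonzero. His construction gives no control of the parity of the degree. Lafont--Roy \cite[\S\S2, 5]{LR} pointed out that the Stiefel--Whitney numbers are lost for this reason, and asked what can be said about the map induced on mod $p$ cohomology, especially for $p=2$. When $\chi(\tN)\neq0$, the degree is a ratio of volumes, which the formula of Harder \cite{Ha} and its successors evaluate in individual cases. When $\chi(\tN)=0$, the degree is not determined by the volume. For real hyperbolic space, Chen \cite{Ch} has constructed closed quotients that do not bound, and Bustamante--Reyes--Riolo \cite{BRR} have constructed closed quotients with many nonzero Stiefel--Whitney classes. Both constructions rely on totally geodesic hypersurfaces, which the other irreducible symmetric spaces of noncompact type do not possess.

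This paper shows that, at $p=2$, the best possible behaviour occurs for every symmetric space: each $N$ receives a tangential map of \emph{odd} degree from some dual $M$. The choice of $M$ is essential, since any double cover of $M$ bounds. We find $M$ by studying fixed points. The Chevalley involution, which in the Hermitian case is complex conjugation, belongs together with the geodesic symmetry to an elementary abelian $2$-group with finite centralizer. As in the work of Rohlfs \cite{Ro}, the fixed points of this group on an arithmetic quotient are governed by conjugacy classes of finite subgroups. Over a suitable field only one class is relevant, and it contributes an odd number of points. An equivariant form of the argument of Deligne--Sullivan and Okun then turns this count into a degree. We do not treat odd primes $p$. The results are collected in Section \ref{sec:summary}.

\section{Dual Symmetric Spaces as Spaces of Involutions}\label{sec:involutions}

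Fix a closed connected $n$-manifold $N=F\backslash\tN$, where $\tN$ is a simply connected symmetric space of compact type and $F$ is a finite group of isometries acting freely. The quotient of $\tN$ by a Sylow $2$-subgroup of $F$ covers $N$ with odd degree. We may therefore assume, through Section \ref{sec:map}, that \emph{$F$ is a $2$-group}. In this section we describe $S$ and $\tN$ inside one complex group, and place the finite groups that we need in an integral model of it.

\subsection{The canonical $K$-bundles}

Let $\uu$ be the Lie algebra of $\Isom(\tN)$, and let $\theta\in\Aut(\uu)$ be induced by the geodesic symmetry at a base point. Write $\uu=\mathfrak k\oplus\mathfrak m$ for the $(\pm1)$-eigenspace decomposition. Then $\mathfrak m$ generates $\uu$. Put $\g=\uu\otimes\C$ and $\g_0=\mathfrak k\oplus i\mathfrak m$. We regard $\Aut(\uu)$ and $\Aut(\g_0)$ as subgroups of $\Aut(\g)$. The involution $\theta$ has the same centralizer $K$ in both.

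Let $U^0$ be the identity component of $\Aut(\uu)$, and let $U=U^0K$. Define
\[
 N_0=\{a\theta a^{-1}\mid a\in U\}\cong U/K,\qquad
 S=\{a\theta a^{-1}\mid a\in \Aut(\g_0)\}\cong\Aut(\g_0)/K .
\]
Thus $S$ is the space of Cartan involutions of $\g_0$. With the Killing metric it is the noncompact dual of $\tN$, its isometry group is $\Aut(\g_0)$, and each $x\in S$ acts on $S$ as the geodesic symmetry at $x$. On the compact side, sending a point to its geodesic symmetry gives a finite covering $\tN\to N_0$, equivariant for $\Ad:\Isom(\tN)\to U$.

\begin{definition}
The \emph{canonical $K$-bundles} are $\Aut(\g_0)\to S$ and $U\to N_0$, and the bundles these induce on quotients of $S$ and of $\tN$. A map is \emph{tangential} if it pulls back canonical bundle to canonical bundle. A map from a closed $n$-manifold to a closed connected $n$-manifold has \emph{odd degree} if the sum of its mod $2$ degrees on the components is $1$.
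\end{definition}

The $K$-modules $\mathfrak m$ and $i\mathfrak m$ are isomorphic, so a tangential map pulls back tangent bundle to tangent bundle.

\subsection{An elementary abelian $2$-group with finite centralizer}

Choose Chevalley generators $e_j,f_j$ of $\g$. They determine a split adjoint group scheme $\bG$ over $\Z$, a maximal torus $T\subset\bG(\C)$ with Lie algebra $\mathfrak t$, and the group $D$ of diagram automorphisms. Put $\bA=\bG\rtimes D$, so that $\bA(\C)=\Aut(\g)$. The \emph{Chevalley involution} $\kappa\in\bA(\Z)$ is given by $e_j\mapsto-f_j$, $f_j\mapsto-e_j$. It inverts $T$. We choose the generators so that $\uu$ is the fixed set of $X\mapsto\kappa(\overline X)$.

Write $T[l]$ for the $l$-torsion of $T$. Let $\Omega\subset\bA(\Z)$ be generated by $T[2]$, by $D$, and by the elements $\exp(e_j)\exp(-f_j)\exp(e_j)$. This group is finite, the normalizer of $T$ in $\bA(\C)$ is $T\Omega$, and $T\cap\bA(\Z)=T[2]$. In particular $\kappa\in\Omega$. All the generators of $\Omega$ commute with $\kappa$, so $\kappa$ is central in $\Omega$ and $\Omega\subset\Aut(\uu)$.

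Let $\delta$ be the image of $\theta$ in $D$. Since $\delta$ permutes the fundamental coweights, its fixed group $T^\delta$ is a torus. Every element of $\delta U^0$ is $U^0$-conjugate to an element of $\delta T^\delta$ \cite[IV.4]{BtD}. After moving the base point we may thus assume that $\theta\in\delta\,T^\delta[2]$.

\begin{definition}
Let $E\subset\Omega$ be generated by $T^\delta[2]$, $\delta$ and $\kappa$. Let $Z$ be the centralizer of $E$ in $\bG(\C)$.
\end{definition}

The group $E$ is an elementary abelian $2$-group containing $\theta$, and so $E\subset K$. (For Chevalley involutions compatible with a real form, see also Adams \cite{Ad}.)

\begin{lemma}\label{lem:E}\mbox{}
\begin{enumerate}
\item $\g^E=0$, and $E$ normalizes no proper parabolic subalgebra of $\g$.
\item $Z$ is a $2$-group contained in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The algebra $\g^\delta$ is semisimple with Cartan subalgebra $\mathfrak t^\delta$, and its simple roots are the restrictions of those of $\g$ \cite[\S8.3]{Ka}. These restrictions form a basis of the character lattice of $T^\delta$. Every root of $\g^\delta$ is conjugate to a simple one, hence is primitive in this lattice, hence is nontrivial on $T^\delta[2]$. The subalgebra fixed by $\delta$ and $T^\delta[2]$ is therefore $\mathfrak t^\delta$. As $\kappa=-1$ there, $\g^E=0$.

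Suppose that $E$ normalizes a proper parabolic subalgebra $\mathfrak q$. Then $E$ preserves the Levi subalgebra $\mathfrak l=(\mathfrak q\cap\uu)\otimes\C$ and the nonzero linear form $X\mapsto\operatorname{tr}(\operatorname{ad}X|_{\mathfrak q})$ on $\mathfrak l$. This gives $\mathfrak l^E\ne0$, a contradiction.

(2) An element $z\in Z$ preserves $\mathfrak t^\delta$, by the first paragraph. This subspace contains a regular element, namely the sum of the fundamental coweights. So $z$ normalizes $T$, and $z=s\omega$ with $s\in T$ and $\omega\in\Omega$. Both $z$ and $\omega$ commute with $\kappa$, so $s\in T[2]$ and $z\in\Omega$.

The map from $Z$ to the Weyl group has its kernel in $T[2]$. Its image acts faithfully on the cocharacter lattice $X$ of $T^\delta$, because $X$ contains a regular element, and it acts trivially on $X/2X=T^\delta[2]$. A finite subgroup of $\mathrm{GL}(X)$ that is trivial modulo $2$ is a $2$-group.
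\end{proof}

\subsection{An integral model for the deck group}

\begin{lemma}\label{lem:F}
After conjugating $F$ in $\Isom(\tN)$, we have $\Ad F\subset T[2^m]\,\Omega$ for some $m\geq3$.
\end{lemma}

\begin{proof}
A finite nilpotent group of automorphisms of a compact Lie algebra normalizes a Cartan subalgebra \cite{BS}. So we may conjugate $\Ad F$ by $U^0$ into $T_c\Omega$, where $T_c=T\cap U^0$. The quotient of $T_c\Omega$ by $T[2^\infty]$ is the semidirect product of the uniquely $2$-divisible group $T_c/T[2^\infty]$ with $\Omega/T[2]$. The first cohomology of a $2$-group with coefficients in a uniquely $2$-divisible module vanishes. Hence a further conjugation by $T_c$ moves $\Ad F$ into $T[2^\infty]\,\Omega$. Both conjugating elements lie in $U^0\subset\Ad\Isom(\tN)$.
\end{proof}

We fix such an $m$, and put $\zeta=e^{2\pi i/2^m}$ and $F_0=\Ad F$. Let $\bH$ be the union of the components of $\bA$ that meet $U$. Then $U$ is a maximal compact subgroup of $\bH(\C)$, and $\Aut(\g_0)\subset\bH(\C)$. The group
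\[
 \Xi=\langle E,F_0\rangle\ \subset\ U\cap\bH(\Z[\zeta])
\]
is finite, since it lies in $T[2^m]\,\Omega$.

\section{An Arithmetic Quotient with an Odd Number of Isolated Fixed Points}\label{sec:arithmetic}

The involution $\theta$ acts on $N_0$ with exactly one isolated fixed point, as we shall see in Section \ref{sec:degree}. Here we construct a finite union $\cM$ of closed quotients of $S$ that has the same property modulo $2$.

\subsection{The ground field}

Let $k=\Q(\zeta+\zeta^{-1})$, a totally real field of degree $d=2^{m-2}\geq2$. It has one place above $2$. Let $v_0$ be the real place given by $k\subset\R$, and let $R=\mathcal O_k[1/2]$. The following fact is classical. It is also the reason for the role of the prime $3$ in the model of $\Z[1/2]$ due to Dwyer--Friedlander \cite{DF}.

\begin{lemma}\label{lem:field}
Let $L/k$ be a totally real Galois extension of $2$-power degree, unramified at all odd primes. Then the rational prime $3$ is inert in $L$. In particular, $3$ is inert in $k$, and if it splits completely in $L/k$, then $L=k$.
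\end{lemma}

\begin{proof}
The Galois closure of $L$ over $\Q$ is a totally real $2$-extension of $\Q$, unramified at odd primes. Its only quadratic subfield is $\Q(\sqrt2)$, so its Galois group is cyclic. The Frobenius element at $3$ is nontrivial on $\Q(\sqrt2)$, and is therefore a generator.
\end{proof}

Write $R/3R=\F_q$, where $q=3^d$.

\begin{lemma}
There is a unit $\varepsilon\in R^\times$ that is negative at $v_0$, positive at the other real places, and a square in $\F_q$.
\end{lemma}

\begin{proof}
The signs and the quadratic character of $\F_q$ give a homomorphism $R^\times/R^{\times2}\to\{\pm1\}^{d+1}$. It is injective, by Lemma \ref{lem:field} applied to $k(\sqrt u)$ for $u$ in the kernel. By the unit theorem both groups have order $2^{d+1}$.
\end{proof}

Put $k'=k(i,\sqrt\varepsilon)\subset\C$ and $R'=R[i,\sqrt\varepsilon]$. The ring $R'$ is finite \'etale over $R$ with group $(\Z/2)^2$, and it contains $\zeta$. Since $-1$ and $\varepsilon$ are squares in $\F_q$, the prime $3$ splits completely in $k'/k$. Fix a prime $\pp$ of $R'$ above $3$.

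\subsection{The twisted group scheme}

For $\sigma\in\operatorname{Gal}(k'/k)$ with $\sigma(i)=(-1)^ai$ and $\sigma(\sqrt\varepsilon)=(-1)^b\sqrt\varepsilon$, put $c_\sigma=\kappa^a\theta^b\in E$.

\begin{definition}
Let $H$ be the form of $\bH$ over $R$ whose points in an $R$-algebra $A$ are
\[
 H(A)=\{h\in\bH(A\otimes_RR')\mid c_\sigma\,\sigma(h)\,c_\sigma^{-1}=h\text{ for all }\sigma\}.
\]
Let $\Lambda=H(R)\subset\bH(R')$ and $Q=\bH(\F_q)$. Let $r:\bH(R')\to Q$ be reduction modulo $\pp$, and let $\Lambda(3)=\Lambda\cap\ker r$.
\end{definition}

\begin{lemma}\label{lem:H}\mbox{}
\begin{enumerate}
\item $H(k_{v_0})=\Aut(\g_0)$, and $H(k_v)=U$ at every other real place $v$.
\item $E$ and $Z$ lie in $\Lambda$.
\item $\operatorname{Gal}(\overline k/k)$ preserves each component of $H_{\overline k}$.
\item $\Lambda(3)$ is torsion-free.
\end{enumerate}
\end{lemma}

\begin{proof}
The value of $c$ on complex conjugation is $\kappa\theta$ at $v_0$, and $\kappa$ at the other real places. This gives (1). The elements of $E$ and $Z$ lie in $\bH(\Z)$ and commute with every $c_\sigma$, which gives (2). The images of $\kappa$ and $\theta$ in $\pi_0(\bH)$ are central, because $\kappa$ commutes with $D$ and $K$ meets every component of $\bH(\C)$. This gives (3). Finally, (4) is Minkowski's lemma, since $\pp$ is unramified over $3$.
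\end{proof}

\subsection{A copy of $E$ that is standard at $3$ and at $v_0$ is standard}

The next proposition is the arithmetic core of the paper.

\begin{proposition}\label{prop:rigid}
Let $\varphi:E\to\Lambda$ be a homomorphism, and let $u\in Q$. Suppose that $r(\varphi(e))=u\,r(e)\,u^{-1}$ for all $e\in E$, and that $\varphi(\theta)\in S$. Then there is $g\in\Lambda$ with $r(g)=u$ and $\varphi(e)=geg^{-1}$ for all $e\in E$.
\end{proposition}

\begin{proof}
\emph{The prime $3$.} Let $\mathcal O_3\subset k_3$ be the completions of $R\subset k$ at $3$. The choice of $\pp$ identifies $H(\mathcal O_3)$ with $\bH(\mathcal O_3)$. This group maps onto $Q$ with a pro-$3$ kernel. Two homomorphisms from the $2$-group $E$ with the same reduction are conjugate under that kernel. So there is $g\in H(\mathcal O_3)$ that reduces to $u$ and satisfies $\varphi(e)=geg^{-1}$ for all $e$.

These equations for $g$ define a $k$-subvariety of $H$, which is finite by Lemma \ref{lem:E}. Hence $g$ is algebraic over $k$. By parts (2) and (3) of Lemma \ref{lem:H}, the formula
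\[
 \rho(\sigma)=g^{-1}\sigma(g)
\]
defines a homomorphism $\rho:\operatorname{Gal}(\overline k/k)\to Z$. The field of definition $L$ of $g$ is thus a Galois $2$-extension of $k$. It embeds in $k_3$, so $3$ splits completely in $L/k$.

\emph{The odd primes.} Let $L_w$ be the completion of $Lk'$ at an odd place, with valuation ring $\mathcal O_w$. Over $\mathcal O_w$ we have $H=\bH$. We use a theorem of Prasad--Yu \cite[Theorem 1.9]{PY}: if a finite group of order prime to the residue characteristic acts on a reductive group over a local field, then its fixed set in the Bruhat--Tits building is the building of the identity component of the fixed subgroup. Since $\g^E=0$, the group $E$ fixes exactly one point in the building of $\bG$ over $L_w$. This must be the standard vertex $x_0$, whose stabilizer in $\bH(L_w)$ is $\bH(\mathcal O_w)$. Now $\varphi(E)\subset\Lambda$ fixes $x_0$, so $E$ fixes $g^{-1}x_0$. Therefore $g\in\bH(\mathcal O_w)$.

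If $\sigma$ is in the inertia group at $w$, it follows that $\rho(\sigma)$ reduces to the identity. Its order is a power of $2$, while the kernel of reduction is a pro-$p$ group with $p$ odd. Hence $\rho(\sigma)=1$, and $L/k$ is unramified at the odd primes.

\emph{The real places.} We claim that any $h\in\bH(\C)$ with $hEh^{-1}\subset U$ lies in $U$. Write $h=h_0\exp(iX)$ with $h_0\in U$ and $X\in\uu$. For $e\in E$ we have
\[
 (heh^{-1})h_0\cdot\exp(iX)=h_0e\cdot\exp(i\,e^{-1}X).
\]
Uniqueness of the polar decomposition gives $X\in\g^E=0$, proving the claim.

At a real place $v\neq v_0$, the claim shows that $g\in U=H(k_v)$. At $v_0$, write $\varphi(\theta)=a\theta a^{-1}$ with $a\in\Aut(\g_0)$. Then $a^{-1}g$ commutes with $\theta$ and conjugates $E$ into $K$. By the claim it lies in $U$, hence in $K$, and so $g\in\Aut(\g_0)=H(k_{v_0})$. Thus $L$ is totally real.

Lemma \ref{lem:field} now gives $L=k$. As $g$ is integral at every odd prime, $g\in\Lambda$.
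\end{proof}

\subsection{The manifold $\cM$ and its fixed points}

Let $k_2$ be the completion of $k$ at the place above $2$. Let $\cB$ be the Bruhat--Tits building of $H^0$ over $k_2$; see \cite{Ti}. It is a locally finite $\mathrm{CAT}(0)$ complex, and $H(k_2)$ acts on it with compact open stabilizers. Let $\cC$ be the set of all simplices of its barycentric subdivision.

\begin{lemma}\label{lem:building}
The set $\cC^E$ is finite, of odd cardinality.
\end{lemma}

\begin{proof}
An element that preserves a simplex of the subdivision fixes it pointwise. So $\cC^E$ is the set of simplices of the fixed set $\cB^E$, which is nonempty and convex. If $\cB^E$ were unbounded, it would contain a ray. Then $E$ would normalize the proper parabolic subgroup that stabilizes the endpoint of this ray. After an embedding of $k_2k'$ in $\C$, this contradicts Lemma \ref{lem:E}. Hence $\cB^E$ is a finite contractible complex, and $|\cC^E|\equiv\chi(\cB^E)=1$ modulo $2$.
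\end{proof}

\begin{definition}
Let $\cM=\Lambda\backslash(S\times Q\times\cC)$, where
\[
 \lambda\cdot(x,u,b)=(\lambda x\lambda^{-1},\ r(\lambda)u,\ \lambda b).
\]
Let $\xi\in\Xi$ act on $\cM$ by $\xi\cdot[x,u,b]=[x,\,u\,r(\xi)^{-1},\,b]$.
\end{definition}

By finiteness of class numbers, $\Lambda$ has finitely many orbits on $Q\times\cC$. The stabilizer of $(u,b)$ is the stabilizer $\Gamma_b$ of $b$ in $\Lambda(3)$. This is a torsion-free arithmetic lattice in $\Aut(\g_0)$. It is cocompact, because $H$ is compact at some real place. (See \cite[Chapters 4, 5]{PlR} for these facts.) Thus $\Lambda$ acts freely on $S\times Q\times\cC$, and $\cM$ is a finite disjoint union of closed manifolds $\Gamma_b\backslash S$, on which $\Xi$ acts by isometries.

\begin{proposition}\label{prop:odd}
The involution $\theta$ has an odd number of isolated fixed points on $\cM$.
\end{proposition}

\begin{proof}
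The $2$-group $E$ acts on the finite set $I$ of these points, so $|I|\equiv|I^E|$ modulo $2$. By Lemma \ref{lem:building}, it suffices to show that $b\mapsto[\theta,1,b]$ is a bijection from $\cC^E$ to $I^E$.

Let $[x,u,b]$ be fixed by $E$. For each $e\in E$ there is a unique $\varphi(e)\in\Lambda$ with
\[
 \varphi(e)\cdot(x,u,b)=(x,\,u\,r(e),\,b).
\]
Uniqueness makes $\varphi$ a homomorphism, and $r(\varphi(e))=u\,r(e)\,u^{-1}$. Near our point, $\theta$ acts as $\varphi(\theta)$ acts near $x\in S$. So the point lies in $I$ exactly when $\varphi(\theta)$ is the geodesic symmetry at $x$, that is, when $\varphi(\theta)=x$.

If $b\in\cC^E$, then $[\theta,1,b]$ is fixed by $E$ and $\varphi$ is the inclusion. This point therefore lies in $I^E$. Conversely, let $[x,u,b]\in I^E$, and let $g$ be given by Proposition \ref{prop:rigid}. Then $g^{-1}\cdot(x,u,b)=(\theta,1,g^{-1}b)$, and $g^{-1}b\in\cC^E$.

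Finally, suppose that $\lambda\cdot(\theta,1,b)=(\theta,1,b')$ with $b,b'\in\cC^E$. Then $\lambda\in\Lambda(3)$. Both $e$ and $\lambda e\lambda^{-1}$ send $(\theta,1,b')$ to $(\theta,r(e),b')$, so they are equal. Hence $\lambda\in Z\cap\Lambda(3)=\{1\}$, and $b=b'$.
\end{proof}

\begin{remark}
For $N=\R P^2$ one can take $k=\Q(\sqrt2)$. Then $\cB$ is a point, $\Lambda$ is the reflection group of the $(2,3,8)$ triangle, and $Q=\mathrm{PGL}_2(\F_9)$. So $\chi(\cM)=-720/48=-15$. This is odd, as Proposition \ref{prop:odd} requires of a surface.
\end{remark}

\section{The Flat Bundle over $\cM$ and Its Completed Sections}\label{sec:bundle}

As in \cite{Ok}, the tangential map will come from a section of a flat principal bundle. In this section we construct equivariant sections after completion at each prime, and compute the degree at the prime $2$. Cohomology has coefficients in $\F_2$ unless stated otherwise. Fix a contractible free $\Xi$-complex $V$ with finite skeleta. For a subgroup $\Xi'\subset\Xi$ and a $\Xi'$-space $X$, write $X_{h\Xi'}=(X\times V)/\Xi'$. Completion at a prime $\ell$ is meant in the sense of Bousfield--Kan \cite{BK}.

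\subsection{The bundle $\cP$}

For $u\in Q$, let $\bH_u$ be the component of the scheme $\bH$ that contains $u$. For $x=a\theta a^{-1}\in S$ with $a\in\Aut(\g_0)$, put $U_x=aU\subset\bH(\C)$. This coset depends only on $x$.

\begin{definition}
Let
\[
 \cP=\Lambda\backslash\{(x,u,b,h)\mid (x,u,b)\in S\times Q\times\cC,\ h\in U_x\cap\bH_u(\C)\},
\]
where $\lambda\in\Lambda$ acts on the last coordinate by $h\mapsto\lambda h$. Lift the action of $\xi\in\Xi$ to $\cP$ by $h\mapsto h\xi^{-1}$. Let $\Pi:\cP\to\cM$ be the projection, and define
\[
 \Theta:\cP\longrightarrow N_0,\qquad \Theta[x,u,b,h]=h^{-1}xh .
\]
\end{definition}

Right multiplication on $h$ makes $\Pi$ a principal $U^0$-bundle. Both $\Pi$ and $\Theta$ are $\Xi$-equivariant. If $a$ lies over $x$ in the canonical bundle of $S$, then $h^{-1}a\in U$ lies over $h^{-1}xh$ in that of $N_0$. This proves:

\begin{lemma}\label{lem:tangent}
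The pullbacks by $\Pi$ and by $\Theta$ of the canonical $K$-bundles are $\Xi$-equivariantly isomorphic.
\end{lemma}

\subsection{Sections at the primes other than $3$}\label{sec:etale}

We recall what we need from \'etale homotopy theory. For a noetherian scheme $Y$, let $\Et_\ell(Y)$ be the $\ell$-completion of its \'etale topological type. This is a functor to spaces, and it sends the spectrum of an algebraically closed field to a contractible space. Let $p\neq\ell$ be a prime, let $W$ be the ring of Witt vectors of $\overline\F_p$, and embed $W$ in $\C$. If $Y$ is a $W$-scheme isomorphic to $\bG_W$, then there are weak equivalences
\begin{equation}\label{eq:etale}
 \Et_\ell(Y_{\overline\F_p})\xrightarrow{\ \sim\ }\Et_\ell(Y)\xleftarrow{\ \sim\ }\Et_\ell(Y_\C)\ \simeq\ Y(\C)^\wedge_\ell ,
\end{equation}
natural in $Y$ \cite[Theorem 8.4, Proposition 8.8]{Fr}. By naturality, they are equivariant for any discrete group of $W$-automorphisms of $Y$. The use of \eqref{eq:etale} at two different primes $p$ to trivialize a flat bundle is the idea of Deligne--Sullivan \cite{DS}.

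\begin{lemma}\label{lem:sections}
For every prime $\ell\neq3$, the fiberwise $\ell$-completion of $\cP_{h\Xi}\to\cM_{h\Xi}$ has a section $s_\ell$.
\end{lemma}

\begin{proof}
A component of $\cM_{h\Xi}$ has the form $(S\times V)/\Delta$, where $\Delta\subset\Lambda\times\Xi$ is the stabilizer of some $(u,b)$. It is a classifying space for $\Delta$. The inclusions $U_x\cap\bH_u(\C)\subset\bH_u(\C)$ are homotopy equivalences. Over this component, our bundle is therefore equivalent to the one associated with the action $h\mapsto\lambda h\xi^{-1}$ of $\Delta$ on $\bH_u(\C)$.

This action is defined over $R'$. Take $p=3$, map $R'$ to $W$ by means of $\pp$, and choose $W\to\C$ extending $R'\subset\C$. By \eqref{eq:etale} for $Y=\bH_u$, the completed bundle is associated with the $\Delta$-space $\Et_\ell(Y_{\overline\F_3})$. The point $u\in Y(\overline\F_3)$ is fixed by $\Delta$, and so provides a section.
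\end{proof}

\subsection{The section at $2$ has odd degree}\label{sec:degree}

Fiberwise $2$-completion of our bundle does not change its cohomology. By restricting $s_2$, we thus obtain for each $\Xi'\subset\Xi$ a homomorphism of $H^*(B\Xi')$-algebras
\[
 \Phi=s_2^*\circ\Theta^*:H^*_{\Xi'}(N_0)\longrightarrow H^*_{\Xi'}(\cM).
\]
These are compatible with restriction to subgroups. By Lemma \ref{lem:tangent}, $\Phi$ takes the equivariant Stiefel--Whitney classes of $N_0$ to those of $\cM$.

\begin{proposition}\label{prop:degree}
The image under $\Phi$ of the generator of $H^n(N_0)$ takes the value $1$ on the fundamental class of $\cM$.
\end{proposition}

\begin{proof}
We use the group $\Xi'=\langle\theta\rangle$, with $H^*(B\Xi')=\F_2[t]$. First, $\theta$ is the only isolated fixed point of $\theta$ on $N_0$. Indeed, if $y$ is such a point, then $\theta$ acts as $-1$ on $T_yN_0$, which is the $(-1)$-eigenspace of $y$ in $\uu$. This eigenspace generates $\uu$, so $y=\theta$.

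Let $N_1=\{\theta\},N_2,N_3,\dots$ be the components of $N_0^\theta$. By the localization theorem \cite[Chapters 3, 5]{AP}, restriction gives an isomorphism
\[
 H^*_{\Xi'}(N_0)[t^{-1}]\cong\prod_jH^*(N_j)[t^{\pm1}].
\]
Let $\tau\in H^n_{\Xi'}(N_0)$ be the equivariant Poincar\'e dual of the point $\theta$. It restricts to the generator of $H^n(N_0)$. In the product above it is $t^n\iota$, where $\iota$ is the idempotent of the first factor.

Let $C$ be a component of $\cM^\theta$. Compose $\Phi$ with restriction to a point of $C$. The result is an $\F_2[t^{\pm1}]$-algebra homomorphism from the product to the domain $\F_2[t^{\pm1}]$. It factors through a single factor and kills nilpotents, so it is restriction to a point of some $N_j$. Evaluating it on the total equivariant Stiefel--Whitney class gives
\[
 (1+t)^{n-\dim C}=(1+t)^{n-\dim N_j}.
\]
So $j=1$ if and only if $C$ is a point. Since $C$ is connected, the idempotent $\Phi(\iota)|_C$ is $0$ or $1$. Hence $\Phi(\tau)|_C$ is $t^n$ if $C$ is a point, and $0$ otherwise.

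The normal bundle $\nu_C$ of an isolated fixed point has equivariant Euler class $t^n$. The integration formula now reads
\[
 \int_{\cM}\Phi(\tau)=\sum_C\int_C\frac{\Phi(\tau)|_C}{e(\nu_C)}
 =\#\{\text{isolated fixed points of }\theta\}\pmod 2 .
\]
This is $1$ by Proposition \ref{prop:odd}.
\end{proof}

\subsection{An odd cover takes care of the prime $3$}\label{sec:cover}

Choose a prime $\pp'$ of $R'$ above a rational prime $p'>3$ with $p'\equiv3\pmod 8$. Let $Q'=\bH(R'/\pp')$, and let $P'$ be a Sylow $2$-subgroup of $Q'$. Define
\[
 \cM'=\Lambda\backslash(S\times Q\times\cC\times Q'/P'),
\]
with $\Xi$ acting trivially on the last factor. Then $\cM'\to\cM$ is an equivariant covering with $[Q':P']$ sheets, an odd number. Let $\cP'$ be the pullback of $\cP$ to $\cM'$.

\begin{lemma}\label{lem:three}\mbox{}
\begin{enumerate}
\item The fiberwise $3$-completion of $\cP'_{hF_0}\to\cM'_{hF_0}$ has a section $s_3$.
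\item The length of the shortest closed geodesic of $\cM'$ tends to infinity with $p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Argue as in Lemma \ref{lem:sections}, with $\pp'$ in place of $\pp$. The stabilizer $\Delta$ now lies in $\Lambda\times F_0$, and its first projection reduces into a conjugate of $P'$. So $\Delta$ acts on $Y_{\overline\F_{p'}}$ through a finite $2$-group $P$. By \eqref{eq:etale}, the completed bundle is pulled back from a fibration over $BP$ with fiber $(U^0)^\wedge_3$. This fiber is connected and simple, and its homotopy groups are uniquely $2$-divisible. The groups $H^{j+1}(P;\pi_j)$ that contain the obstructions to a section therefore vanish.

(2) The residue field of $\pp'$ has order $q'=p'^f$, where $f$ divides $[k':\Q]$. Up to a power of $q'$, the order of $Q'$ is $|\pi_0(\bH)|\prod_j(q'^{d_j}-1)$, where the $d_j$ are the degrees of the Weyl group. Since $p'\equiv3\pmod8$, we have $\operatorname{ord}_2(p'^a-1)\leq2+\operatorname{ord}_2(a)$. So $|P'|$ divides an integer $e$ that does not depend on $p'$.

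The fundamental group of a component of $\cM'$ lies in one of finitely many lattices $\Gamma_b$. If $\gamma\ne1$ belongs to it, then $\gamma^e\neq1$ and $\gamma^e\equiv1\pmod{\pp'}$. Each $\Gamma_b$ has finitely many nontrivial conjugacy classes with translation length below a given bound. Each such class is trivial modulo only finitely many primes.
\end{proof}

\section{Construction of the Tangential Map}\label{sec:map}

It remains to assemble the sections $s_\ell$ into an actual section, and to pass from $N_0$ to $N$.

\subsection{A Hasse principle for torsors}

The next lemma is a variant of Sullivan's Hasse principle for maps \cite[\S3]{Su}. We include a proof because we need twisted coefficients, as well as the last assertion.

\begin{lemma}\label{lem:hasse}
Let $X'\to X$ be a map of finite complexes. Let $\cG\to X$ be a bundle of compact connected Lie groups, and let $\cT\to X$ be a $\cG$-torsor. Suppose that, for every prime $\ell$, the fiberwise $\ell$-completion of $\cT$ has a section $s_\ell$. Then $\cT$ has a section $s$. It can be chosen so that $s$ and $s_2$ induce the same map $H^*(\cT|_{X'})\to H^*(X')$.
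\end{lemma}

\begin{proof}
Up to equivalence, $\cT$ is the bundle of vertical paths between two sections of the bundle $B\cG$ of classifying spaces: the classifying section and the base section. The fibers of $B\cG$ are simply connected. Its fiberwise Postnikov tower gives bundles of loop groups $\cG_j$ and torsors $\cT_j$, with homotopy in degrees at most $j$. Completing fiberwise at $\ell$ gives $\cG_j^\ell$ and $\cT_j^\ell$.

Let $\pi_j$ be the local system of $j$-th homotopy groups of $\cG$. The stage $B\cG_j\to B\cG_{j-1}$ is induced by a fiberwise map to $K(\pi_j,j+2)$. On spaces of sections this gives an exact sequence of groups
\begin{multline*}
 \pi_{i+1}\Sec\cG_{j-1}\to H^{j-i}(X;\pi_j)\to\pi_i\Sec\cG_j\\
 \to\pi_i\Sec\cG_{j-1}\xrightarrow{\ \partial\ }H^{j+1-i}(X;\pi_j)\qquad(i\geq0),
\end{multline*}
in which the second map has central image. It maps to the analogous sequence for $\cG^\ell$, whose cohomology terms are obtained by tensoring with $\Z_\ell$.

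By induction on $j$, the groups $\pi_i\Sec\cG_j$ are finitely generated and nilpotent. Likewise the groups $\pi_i\Sec\cG^\ell_j$ are nilpotent and Ext-$\ell$-complete, since this property passes to kernels, cokernels and extensions. On finitely generated nilpotent groups, $\ell$-completion is exact and agrees with pro-$\ell$ completion \cite[Chapter VI]{BK}. The five lemma therefore identifies $\pi_i\Sec\cG^\ell_j$ with the pro-$\ell$ completion of $\pi_i\Sec\cG_j$. In particular, $\prod_\ell\pi_0\Sec\cG_j^\ell$ is the profinite completion $\widehat A_j$ of $A_j=\pi_0\Sec\cG_j$.

Suppose that $\cT_{j-1}$ has a section $y$; this holds for $j=1$. The obstruction to lifting $y$ to $\cT_j$ is a class $o(y)\in H^{j+1}(X;\pi_j)$. Composition of paths gives $o(ya)=o(y)+\partial a$ for $a\in A_{j-1}$, and the same formula holds after completion. The truncation of the family $(s_\ell)$ equals $y\hat a$ for some $\hat a\in\widehat A_{j-1}$, and it does lift. Hence $-o(y)$ lies in the closure of $\partial A_{j-1}$ for the profinite topology. Subgroups of finitely generated abelian groups are closed in this topology. So $o(ya)=0$ for some $a\in A_{j-1}$, and $\cT_j$ has a section. Taking $j>\dim X$, we obtain a section $s'$ of $\cT$.

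For this $j$, write $s_2=s'\hat a$, with $\hat a$ in the pro-$2$ completion of $A_j$. This finitely generated pro-$2$ group acts on the finite group $H^*(\cT|_{X'})$. The kernel of the action has finite index, so it is open. Thus some $a\in A_j$ acts as $\hat a$ does, and we take $s=s'a$.
\end{proof}

\subsection{Descent to $N$}

\begin{proposition}\label{prop:main}
There are a torsion-free cocompact arithmetic lattice $\Gamma\subset\Isom(S)$ and a tangential map $\Gamma\backslash S\to N$ of odd degree. The injectivity radius of $\Gamma\backslash S$ can be made arbitrarily large.
\end{proposition}

\begin{proof}
Let $B$ be the $(n+1)$-skeleton of $V$. It is finite and $n$-connected, and $n\ge2$. Put
\[
 X=(\cM'\times B)/F_0,\qquad \cT=(\cP'\times B)/F_0,\qquad X'=\cM'\times\{*\}.
\]
Then $\cT$ is a torsor under the bundle of groups defined by the conjugation action of $F_0$ on $U^0$. Lemmas \ref{lem:sections} and \ref{lem:three} supply the sections needed for Lemma \ref{lem:hasse}. Composing the resulting section with $\Theta$, we obtain an $F_0$-equivariant map
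\[
 f_0:\cM'\times B\longrightarrow N_0 .
\]
By Lemma \ref{lem:tangent}, it pulls back the canonical bundle of $N_0$ to that of $\cM'$, equivariantly. By Proposition \ref{prop:degree}, and because $[Q':P']$ is odd, its restriction to $\cM'\times\{*\}$ has odd degree.

Pull back the covering $\tN\to N_0$ along $f_0$. The group $F$ acts on the pullback, through $F_0$ on $\cM'\times B$ and in the given way on $\tN$. Since $B$ is simply connected, the pullback is $\tM\times B$ for a finite covering $\tM\to\cM'$. Explicitly, a point of $\tM$ over $z\in\cM'$ is a component of the preimage of $\{z\}\times B$. This description shows that $F$ acts on $\tM$ by isometries, and diagonally on $\tM\times B$. We obtain an $F$-equivariant map
\[
 \tilde f:\tM\times B\longrightarrow\tN .
\]
It preserves the canonical bundles equivariantly and has odd degree on $\tM\times\{*\}$.

We claim that $F$ acts freely on $\tM$. Otherwise an involution $\alpha\in F$ fixes a point $z$, and $\tilde f$ restricts to an $\alpha$-equivariant map $\{z\}\times B\to\tN$. As $\alpha$ acts freely on $\tN$, it acts freely on $B$ too. The $(n+1)$-st power of the class of the double cover vanishes on the $n$-manifold $\tN/\langle\alpha\rangle$. It does not vanish on $B/\langle\alpha\rangle$, because $B$ is $n$-connected. This contradiction proves the claim.

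The bundle $(\tM\times B)/F\to\tM/F$ has an $n$-connected fiber, so it has a section. This is an equivariant map $\beta:\tM\to B$, and $\beta$ is null-homotopic. The equivariant map $z\mapsto\tilde f(z,\beta(z))$ therefore has odd degree, and it descends to a tangential map $\tM/F\to N$ of odd degree. The restriction to at least one component $M$ has odd degree. This $M$ shares a finite cover with a component of $\cM$, so $M=\Gamma\backslash S$ with $\Gamma$ arithmetic.

A closed geodesic of length $l$ in $M$ gives one of length at most $|F|\,l$ in $\cM'$. The last assertion now follows from Lemma \ref{lem:three}(2).
\end{proof}

\begin{remark}\label{rem:level}
If $N=\tN=N_0$, then $M$ is a component of $\cM'$, and so $\Gamma\subset\Lambda(3)$.
\end{remark}

\section{Consequences for Characteristic Numbers}\label{sec:consequences}

\subsection{Stiefel--Whitney numbers}

\begin{corollary}\label{cor:cobordant}
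Let $f:M\to N$ be as in Proposition \ref{prop:main}. Then $f^*:H^*(N;\F_2)\to H^*(M;\F_2)$ is injective and preserves Stiefel--Whitney classes, and $M$ is cobordant to $N$.
\end{corollary}

\begin{proof}
Injectivity follows from Poincar\'e duality, since the degree is odd. As $f$ is tangential, the two manifolds have the same Stiefel--Whitney numbers. They are cobordant by Thom's theorem \cite{Th}.
\end{proof}

For example, the Wu manifold $\mathrm{SU}(3)/\mathrm{SO}(3)$ has $w_1=0$ and $w_2w_3\ne0$. So $\mathrm{SL}_3(\R)/\mathrm{SO}(3)$ has a closed orientable quotient that does not bound and has no $\mathrm{spin}^c$ structure.

\subsection{The proportionality factor}

Suppose that $U$ and $K$ have equal rank, which is to say that $\chi(\tN)\ne0$. The \emph{proportionality factor} of a closed manifold $M=\Gamma\backslash S$ is $\mu(M)=\chi(M)/\chi(\tN)$. The first assertion below is well known.

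\begin{corollary}\label{cor:factor}
If $\Gamma$ lies in the identity component $\Isom^0(S)$, then $\mu(M)$ is an integer. For some such $\Gamma$ it is odd.
\end{corollary}

\begin{proof}
Let $T_K$ be a maximal torus of $K^0$. Then $Y=\Gamma\backslash\Isom^0(S)/T_K$ is a compact complex manifold, and its Chern numbers are proportional to those of the flag manifold $U^0/T_K$ \cite{GS}. The flag manifold has Todd genus $1$. So the factor is the Todd genus of $Y$, which is an integer by the index theorem. The two spaces fiber over $M$ and over $\tN=U^0/K^0$, with the same fiber $K^0/T_K$. Comparing Euler characteristics shows that the factor is $\mu(M)$.

Now apply Proposition \ref{prop:main} with $N=\tN$. The canonical bundle of $\tN$ reduces to $K^0$. Hence so does that of $M$, which means that $\Gamma\subset\Isom^0(S)$. By naturality of the Euler class, $\mu(M)=\pm\deg f$.
\end{proof}

\begin{corollary}\label{cor:rankone}
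The rank one symmetric spaces of noncompact type that cover a closed manifold of odd Euler characteristic are exactly
\[
 \R H^{2j},\qquad \C H^j\ \ (j\not\equiv3\bmod4),\qquad \mathbb H H^{2j},\qquad \mathbb OH^2 .
\]
\end{corollary}

\begin{proof}
For existence, apply Corollary \ref{cor:cobordant} to $\R P^{2j}$, $\C P^{2j}$, $\mathbb HP^{2j}$ and $\mathbb OP^2$. For $j\equiv1\pmod4$, apply it to the quotient of $\C P^j$ by a free antiholomorphic involution, which has Euler characteristic $(j+1)/2$.

Conversely, closed manifolds of odd dimension have $\chi=0$. For $j\geq2$ the group $\Isom(\mathbb HH^j)$ is connected, so $j+1$ divides $\chi(M)$ by Corollary \ref{cor:factor}. The group $\Isom(\C H^j)$ has two components, so $j+1$ divides $2\chi(M)$.
\end{proof}

\subsection{The cobordism class is not a profinite invariant}

Hughes--Ng \cite{HN} proved that two closed aspherical manifolds are cobordant, and have the same signature modulo $8$, if their fundamental groups are good in the sense of Serre and have isomorphic profinite completions. They note that without goodness the dimensions can differ. We show that both conclusions can fail even when the dimensions agree. The device of changing the real form while keeping the finite places is taken from Aka \cite{Ak} and Kammeyer--Kionke--Raimbault--Sauer \cite{KKRS}.

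\begin{corollary}\label{cor:profinite}
There are two aspherical smooth complex projective varieties of dimension $48$, whose fundamental groups are residually finite with isomorphic profinite completions, and whose Euler characteristics have different parities. They are not cobordant, and their signatures differ modulo $2$.
\end{corollary}

\begin{proof}
Let $N$ be the Grassmannian of $3$-planes in $\C^{11}$. Then $N=\tN=N_0$ and $\chi(N)=165$. For $a=2,3,5$, let $G_a$ be the special unitary group, relative to $k(i)/k$, of the diagonal Hermitian form with $a$ entries $\varepsilon$ and $11-a$ entries $1$. Its symmetric space $S_a$ has complex dimension $a(11-a)$. The group $G_3$ is the simply connected cover of $H^0$.

Let $\Gamma\subset\Lambda(3)$ be as in Remark \ref{rem:level}, and let $\Gamma_3$ be its preimage in $G_3(k)$. The order of $3$ modulo $11$ is $5$, so $k_3$ contains no primitive eleventh root of unity. The map $G_3(k_3)=\mathrm{SL}_{11}(k_3)\to H^0(k_3)$ is therefore injective, and the closure of $\Gamma_3$ in $G_3(k_3)$ is torsion-free. The cokernel of $G_3(k)\to H^0(k)$ is abelian of exponent $11$, so $\Gamma_3$ has odd index in $\Gamma$. Hence $X_3=\Gamma_3\backslash S_3$ has odd Euler characteristic.

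Each $G_a$ has real rank at least $2$, so its congruence kernel is central \cite[Theorem 9.24]{PlR}. As $\mathrm{SU}(a,11-a)$ is not simply connected, this kernel is trivial \cite{PrR}. Together with strong approximation, this identifies $\widehat\Gamma_3$ with a compact open subgroup $\mathcal K$ of the finite adelic group $G_3(\mathbb A_f)$. Hermitian forms of the same odd rank over a nonarchimedean local field are similar, and unimodular ones are integrally isometric at the unramified places. So $G_a(\mathbb A_f)\cong G_3(\mathbb A_f)$, place by place.

For $a=2,5$, put $\Gamma_a=G_a(k)\cap\mathcal K$. These cocompact lattices are torsion-free, as one sees at the place $3$, and $\widehat\Gamma_a\cong\mathcal K$. Let $X_a=\Gamma_a\backslash S_a$. The required varieties are $X_3\times X_3$ and $X_2\times X_5$, of dimensions $24+24$ and $18+30$. By Corollary \ref{cor:factor}, $\chi(X_5)$ is a multiple of $\binom{11}{5}=462$, so it is even. Finally, the parity of $\chi$ is a cobordism invariant, and it equals the parity of the signature.
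\end{proof}

\section{Summary of Results}\label{sec:summary}

Proposition \ref{prop:main} and Corollaries \ref{cor:cobordant} and \ref{cor:factor} together give the following.

\begin{theorem}
Let $N$ be a closed connected manifold whose Riemannian universal cover is a symmetric space of compact type, and let $S$ be the dual symmetric space of noncompact type. Then there are closed connected arithmetic manifolds $M=\Gamma\backslash S$, of arbitrarily large injectivity radius, with the following properties.
\begin{enumerate}
\item There is a tangential map $f:M\to N$ of odd degree.
\item The homomorphism $f^*:H^*(N;\F_2)\to H^*(M;\F_2)$ is injective, and it takes $w(N)$ to $w(M)$.
\item $M$ is cobordant to $N$.
\item If $N$ is simply connected and $\chi(N)\neq0$, then $\Gamma\subset\Isom^0(S)$, and the proportionality factor $\chi(M)/\chi(N)$ is an odd integer.
\end{enumerate}
\end{theorem}

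As applications, Corollary \ref{cor:rankone} lists the rank one geometries that admit closed manifolds of odd Euler characteristic, and Corollary \ref{cor:profinite} shows that the dimension and the profinite fundamental group of a closed aspherical manifold do not determine its cobordism class.

\begin{thebibliography}{KKRS}

\bibitem[Ad]{Ad} J. Adams, \emph{The real Chevalley involution}, Compos. Math. 150 (2014).

\bibitem[Ak]{Ak} M. Aka, \emph{Arithmetic groups with isomorphic finite quotients}, J. Algebra 352 (2012).

\bibitem[AP]{AP} C. Allday and V. Puppe, \emph{Cohomological Methods in Transformation Groups}, Cambridge Univ. Press, 1993.

\bibitem[Bo]{Bo} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

\bibitem[BS]{BS} A. Borel and J.-P. Serre, \emph{Sur certains sous-groupes des groupes de Lie compacts}, Comment. Math. Helv. 27 (1953).

\bibitem[BK]{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy Limits, Completions and Localizations}, Lecture Notes in Math. 304, Springer, 1972.

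\bibitem[BtD]{BtD} T. Br\"ocker and T. tom Dieck, \emph{Representations of Compact Lie Groups}, Springer, 1985.

\bibitem[BRR]{BRR} M. Bustamante, E. Reyes and S. Riolo, \emph{Stably tangential strict hyperbolization}, arXiv:2604.05956.

\bibitem[Ch]{Ch} J. G. Chen, \emph{Non-cobordant hyperbolic manifolds}, arXiv:2501.11610.

\bibitem[DS]{DS} P. Deligne and D. Sullivan, \emph{Fibr\'es vectoriels complexes \`a groupe structural discret}, C. R. Acad. Sci. Paris 281 (1975).

\bibitem[DF]{DF} W. G. Dwyer and E. M. Friedlander, \emph{Topological models for arithmetic}, Topology 33 (1994).

\bibitem[Fr]{Fr} E. M. Friedlander, \emph{\'Etale Homotopy of Simplicial Schemes}, Ann. of Math. Studies 104, Princeton Univ. Press, 1982.

\bibitem[GS]{GS} P. Griffiths and W. Schmid, \emph{Locally homogeneous complex manifolds}, Acta Math. 123 (1969).

\bibitem[Ha]{Ha} G. Harder, \emph{A Gauss--Bonnet formula for discrete arithmetically defined groups}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971).

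\bibitem[Hi]{Hi} F. Hirzebruch, \emph{Automorphe Formen und der Satz von Riemann--Roch}, Symposium Internacional de Topolog\'ia Algebraica, Mexico City, 1958.

\bibitem[HN]{HN} S. Hughes and A. Ng, \emph{Cobordism, spin structures, and profinite completions}, arXiv:2601.05706.

\bibitem[Ka]{Ka} V. G. Kac, \emph{Infinite Dimensional Lie Algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem[KKRS]{KKRS} H. Kammeyer, S. Kionke, J. Raimbault and R. Sauer, \emph{Profinite invariants of arithmetic groups}, Forum Math. Sigma 8 (2020).

\bibitem[LR]{LR} J.-F. Lafont and R. Roy, \emph{A note on the characteristic classes of non-positively curved manifolds}, Expo. Math. 25 (2007); section numbers refer to arXiv:math/0410125.

\bibitem[Ok]{Ok} B. Okun, \emph{Nonzero degree tangential maps between dual symmetric spaces}, Algebr. Geom. Topol. 1 (2001); and Ph.D. thesis, SUNY Binghamton, 1994.

\bibitem[PlR]{PlR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

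\bibitem[PrR]{PrR} G. Prasad and A. Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).

\bibitem[PY]{PY} G. Prasad and J.-K. Yu, \emph{On finite group actions on reductive groups and buildings}, Invent. Math. 147 (2002).

\bibitem[Ro]{Ro} J. Rohlfs, \emph{Arithmetisch definierte Gruppen mit Galoisoperation}, Invent. Math. 48 (1978).

\bibitem[Su]{Su} D. Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann. of Math. 100 (1974).

\bibitem[Th]{Th} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954).

\bibitem[Ti]{Ti} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979.

\end{thebibliography}

\end{document}
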